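# Infinite density and the failure of the Li–Yau inequality under critical integrability of the mean curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** For surfaces, the integral of the squared mean curvature bounds multiplicities and area ratios. It is shown that in every dimension $m\ge3$ its scale invariant analogue, the integral of the $m$-th power, bounds neither. In particular, there are compactly supported integral $m$ varifolds in $\mathbf R^{m+1}$ with mean curvature in $L^m$ and a point of infinite density. This answers a question of Menne. The possible rates of growth of the density ratio are characterised by the convergence of a series, and $L^{m,2}$ is shown to be the largest of the Lorentz spaces $L^{m,q}$ in which the two dimensional density theory survives.

## Introduction

### Overview

The integral $\int|\mathbf h|^m$ of the mean curvature of an $m$ dimensional surface is invariant under scaling. If $m=2$, it prevents concentration of area. A closed immersed surface with a point of multiplicity $N$ satisfies $\int|\mathbf h|^2\ge16\pi N$ by Li and Yau [LY82]. All its area ratios are bounded in terms of that integral by Simon [Sim93]. The density of an integral $2$ varifold with $\mathbf h\in L^2$ is finite and upper semicontinuous by Kuwert and Schätzle [KS04, Appendix A].

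For $m\ge3$, Menne [Men23] proved an area formula for the Gauss map, and the sharp lower bound for $\int|\mathbf h|^m$, for integral varifolds of codimension one. Points of infinite density require a separate argument there, and the section devoted to them leaves open whether they exist. Allard's theory [All72] excludes them if $\mathbf h\in L^p$ with $p>m$. For real multiplicities, an unbounded Sobolev function provides an example, see [Men23]. However, its mean curvature is tangential, which is impossible for integral varifolds by Brakke [Bra78, 5.8].

This paper shows that all three of the two dimensional statements fail for every $m\ge3$, and determines what replaces them.

### Description of results

**General hypothesis.** *Suppose $3\le m<n$ are integers, $U$ is open in $\mathbf R^n$, $V$ is an integral $m$ varifold in $U$, and there is $\mathbf h\in L^m_{\rm loc}(\|V\|,\mathbf R^n)$ with*
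$$\delta V(g)=-\textstyle\int g\bullet\mathbf h\,\mathrm d\|V\|\qquad\text{for }g\in C_c^\infty(U,\mathbf R^n).$$

Abbreviate $D(a,r)=r^{-m}\|V\|\,\mathbf B(a,r)$. The main result describes how fast this ratio can grow.

**Characterisation of the growth of density ratios, see 2.2 and 6.5.** *Suppose $3\le m<n$ and $r_j$ decreases strictly to $0$. Then the following two conditions are equivalent.*

1. *There is a compactly supported $V$ satisfying the general hypothesis with $U=\mathbf R^n$ such that $2^{-j}D(0,r_j)$ has a positive, finite limit.*
2. $\displaystyle\sum_{j}2^j\big(1+\log(r_j/r_{j+1})\big)^{1-m/2}<\infty.$

*In particular, points of infinite density occur in every dimension $m\ge3$ and every codimension.*

Thus $D(a,r)=o(\log(1/r)^{m/2-1})$ always holds, and every smaller power of the logarithm occurs, see 6.6. These examples consist of smooth hypersurfaces meeting along balanced junctions. The phenomenon does not depend on junctions.

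**Failure of the Li–Yau inequality, see 5.3.** *Suppose $m\ge4$ and $n=m+1$, or $m=3$ and $n=16$. Then some closed $m$ dimensional manifold admits smooth immersions into $\mathbf R^n$ with uniformly bounded $\int|\mathbf h|^m$ and points of arbitrarily large multiplicity.*

When $m=2$, the space $L^m$ equals the Lorentz space $L^{m,2}$. It is the latter which governs the density.

**The sharp condition for finite density, see 2.3 and 7.5.** *If $V$ satisfies the general hypothesis and $\mathbf h$ is locally in $L^{m,2}$, then the density of $V$ is finite and upper semicontinuous. If $n\ge m+2$, or $m=3$ and $n=4$, there is such a $V$ with a point of infinite density except that $\mathbf h$ belongs to $L^{m,q}$ for every $q>2$ instead.*

The upper bounds follow quickly from the monotonicity identity. The substance of the paper is the examples.

Each example is a cone whose link changes slowly with $t=-\log|z|$. Suppose the link has area of order $\theta$, and its mean curvature and speed are of order $\varepsilon$. Doubling its area then takes at least a time of order $\varepsilon^{-2}$. If this time is achieved, the contribution to $\int|\mathbf h|^m$ is of order $\theta\varepsilon^{m-2}$. The difficulty is to change an integer multiplicity *continuously* with $\varepsilon$ small. The simplest paths have $\varepsilon\approx1/\theta$, which suffices for $m\ge4$ and just fails for $m=3$. Smaller values of $\varepsilon$ are obtained from cycles in which two nearly equal forces almost cancel, and from a gear train built of great circles.

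### Possible lines of further study

Three cases are not settled here: smooth hypersurfaces for $m=3$, smooth embedded hypersurfaces for $m\ge3$, and the sharpness of $L^{m,2}$ in codimension one for $m\ge4$. Nor is it decided whether the density always exists in $[0,\infty]$ under the general hypothesis.

### Organisation of the paper

Section 1 fixes notation and Section 2 contains the upper bounds. Sections 3 and 4 prepare the constructions. Sections 5, 6 and 7 are independent of one another and contain the examples.

## 1 Notation

The notation for varifolds is that of [Men23]. In particular, $\mathbf B(a,r)$ is a closed ball and $\boldsymbol\Theta^m$ is the density. Mean curvature is the trace of the second fundamental form. The integral $\int|\mathbf h|^m\,\mathrm d\|V\|$ is called the *energy*, and
$$\|\mathbf h\|_{m,q}^q=\int_0^\infty\lambda^{q-1}\|V\|(\{|\mathbf h|>\lambda\})^{q/m}\,\mathrm d\lambda .$$
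The spaces $L^{m,q}$ increase with $q$, and $L^{m,m}=L^m$. The mean curvature of a sum of varifolds is almost everywhere a convex combination of those of the summands, so it can be estimated sheet by sheet.

Always $m\ge3$. Constants implied by $O$ and $\asymp$ depend only on $m$, unless indicated otherwise.

## 2 Upper bounds for density ratios

This section draws the consequences of the monotonicity identity which will later be shown to be optimal.

**2.1.** Suppose $V$ satisfies the general hypothesis, $\mathbf B(a,r)\subset U$, and $0<s\le r$. Let $\psi(E)=\int_E|\mathbf h|^m\,\mathrm d\|V\|$, let $R=\mathbf B(a,r)\setminus\mathbf B(a,s)$, and define
$$Z(s)=D(a,s)+m^{-1}s^{-m}\textstyle\int_{\mathbf B(a,s)}(z-a)\bullet\mathbf h\,\mathrm d\|V\|.$$
Hölder's inequality gives
$$|Z(s)-D(a,s)|\le D(a,s)^{1-1/m}\psi(\mathbf B(a,s))^{1/m}.\tag{1}$$
Since $\mathbf h$ is perpendicular [Bra78, 5.8], the monotonicity identity [Sim83, §17] reads
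$$Z(r)-Z(s)=\int_R\Big(\frac{|(z-a)^\perp|^2}{|z-a|^{m+2}}+\frac{(z-a)^\perp\bullet\mathbf h}{m|z-a|^m}\Big)\,\mathrm d\|V\|.$$
Completing the square yields
$$Z(s)\le Z(r)+I(s,r),\qquad I(s,r)=\textstyle\int_R|z-a|^{2-m}|\mathbf h|^2\,\mathrm d\|V\|.\tag{2}$$
If $D(a,\cdot)\le M$ on $(s,r]$, then summation over dyadic shells and Hölder's inequality give
$$I(s,r)=O\Big(\psi(R)^{2/m}\big(M(1+\log(r/s))\big)^{1-2/m}\Big).\tag{3}$$

**2.2 Theorem.** *Suppose $V$ satisfies the general hypothesis and $a\in U$. Then the following two statements hold.*

1. *$D(a,r)=o(\log(1/r)^{m/2-1})$ as $r\to0+$.*
2. *If $r_j$ decreases to $0$ and $2^{-j}D(a,r_j)\to c$ with $0<c<\infty$, then $\sum_j2^j(1+\log(r_j/r_{j+1}))^{1-m/2}<\infty$.*

*Proof.* Let $M$ be the supremum of $D(a,\cdot)$ on $[s,r]$. By (1)–(3) and Young's inequality,
$$M=O\big(D(a,r)+\psi(\mathbf B(a,r))(1+\log(r/s))^{m/2-1}\big).$$
As $\psi(\mathbf B(a,r))\to0$ for $r\to0+$, the first statement follows.

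For the second, suppose $j$ is large. Since $D(a,\cdot)$ is upper semicontinuous, there is a largest $s_j\in[r_{j+1},r_j]$ with $D(a,s_j)\ge\frac32c2^j$. By (1), $Z(s_j)-Z(r_j)\ge c2^j/4$. Now (2) and (3), with $M=\frac32c2^j$, imply
$$c2^j\big(1+\log(r_j/r_{j+1})\big)^{1-m/2}=O\big(\psi(\mathbf B(a,r_j)\setminus\mathbf B(a,r_{j+1}))\big).$$
The right side is summable. ∎

**2.3 Theorem.** *Suppose $V$ satisfies the general hypothesis and $\mathbf h$ is locally in $L^{m,2}$.*

*Then $\boldsymbol\Theta^m(\|V\|,\cdot)$ is a real valued, upper semicontinuous function on $U$. If $U=\mathbf R^n$ and $V$ has compact support, then $D(a,r)=O(\|\mathbf h\|_{m,2}^m)$ for all $a$ and $r$.*

*Proof.* Let $M$ be as in the preceding proof, and let $\eta$ be the $L^{m,2}$ quantity of the restriction of $\mathbf h$ to $\mathbf B(a,r)$. For measurable $E\subset R$ and $\rho>0$,
$$\textstyle\int_E|z-a|^{2-m}\,\mathrm d\|V\|=O\big(M\rho^2+\rho^{2-m}\|V\|(E)\big).$$
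Choose $\rho^m=\|V\|(E)/M$ and integrate over the superlevel sets of $|\mathbf h|^2$. This gives $I(s,r)=O(M^{1-2/m}\eta^2)$. As $\psi(\mathbf B(a,r))=O(\eta^m)$, (1) and (2) imply
$$M=O(D(a,r)+\eta^m).$$
Letting $r\to\infty$ proves the last assertion.

In general, $D$ is thus locally bounded, and $D(a,s)\le D(a,r)+o(1)$ for $s\le r\to0+$, locally uniformly in $a$. This yields existence, finiteness and upper semicontinuity of the density. ∎

**2.4 Remark.** Inequality (2) is the argument of [KS04, Appendix A]. Its use for $m\ge3$, and logarithmic bounds for density ratios, appear in [Men23].

## 3 Slowly varying cones

In this section families of links are converted into varifolds. From now on $t=-\log|z|$.

**3.1 Lemma.** *Suppose $f(t,\cdot)$ is a smooth family of immersions of an $m-1$ dimensional manifold into $\mathbf S^{n-1}$, with second fundamental form $A$, mean curvature $h$, and velocity $v=\partial_tf$ satisfying $|v|\le1$.*

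*Then $X=e^{-t}f$ is an immersion. Its area element is comparable to $e^{-mt}\,\mathrm dt$ times that of $f(t,\cdot)$, and its mean curvature $H$ satisfies*
$$|X||H|=O\big(|h|+|v|+|\partial_tv|+|v||\nabla v|+|v|^2|A|\big),$$
*where $\nabla v$ is the differential of $v$ along the link, measured in the induced metric.*

*Proof.* At a given point $(t_0,\xi_0)$ use normal coordinates $\xi$ for $f(t_0,\cdot)$. Replace $\xi$ by $\xi-(t-t_0)b$, where $b$ represents the tangential part of $v$. At this point, the new velocity $\tilde v$ is the normal part of $v$, and
$$|\partial_t\tilde v|\le|\partial_tv|+2|v||\nabla v|+(1+|A|)|v|^2.$$
The metric induced by $X$ there is $e^{-2t}\operatorname{diag}(1+|\tilde v|^2,1,\dots,1)$. Hence $|X|H$ is the component normal to $X$ of
$$h-(m-1)f+(1+|\tilde v|^2)^{-1}(f-2\tilde v+\partial_t\tilde v).$$
Since $\tilde v-f$ is tangent to $X$, the normal component of $f$ has length at most $|v|$. ∎

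**3.2.** A *move of duration $T\ge1$* between two cones is a varifold which satisfies the general hypothesis in $\mathbf R^n\setminus\{0\}$, equals the first cone for $t\le0$, and equals the second for $t\ge T$. Its energy refers to the region $0\le t\le T$.

A move has *size* $(\theta,\varepsilon)$ if it has mass $O(\theta e^{-mk})$ in each shell $k\le t\le k+1$ and satisfies $|z||\mathbf h|=O(\varepsilon)$. Its energy is then $O(T\theta\varepsilon^m)$.

Moves can be concatenated after rescaling. To *vary a parameter in time $T$* means to make it an affine function of $\sigma(t/T)$, where $\sigma$ is a fixed smooth step function which is constant near $0$ and $1$.

**3.3 Lemma.** *Suppose $V$ satisfies the general hypothesis in $\mathbf R^n\setminus\{0\}$ and is supported in $\{t\ge0\}$ apart from a compact smooth piece. Suppose its mass in $\{k\le t\le k+1\}$ is at most $\theta_ke^{-mk}$, with $e^{-k}\theta_k$ bounded.*

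1. *If $V$ has finite energy, it satisfies the general hypothesis in $\mathbf R^n$.*
2. *If $|z||\mathbf h|\le\varepsilon_k$ on these shells, $1\le q\le m$, and $\sum_k\theta_k^{q/m}\varepsilon_k^q<\infty$, then $\mathbf h\in L^{m,q}$.*

*Proof.* The mass in $\mathbf B(0,r)$ is at most a multiple of $r^{m-1}$. Cutting off a test field at distance $r$ from the origin therefore produces an error which tends to $0$ with $r$. The second statement follows from the subadditivity of $s\mapsto s^{q/m}$ and the bound $|\mathbf h|\le e^{k+1}\varepsilon_k$ on the $k$-th shell. ∎

**3.4 Remark.** Slow motion in the variable $\log|z|$ was used by Hutchinson and Meier [HM86] to obtain nonunique tangent cones with $\mathbf h\in L^m$.

## 4 Rotationally symmetric minimal links

The building blocks in codimension one are the minimal hypersurfaces of Otsuki [Ots70], see also [HL71]. The properties needed are derived here.

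**4.1.** Let $p=m-2$ and
$$\mathbf H=\{(\zeta,y)\in\mathbf C\times\mathbf R:|\zeta|^2+y^2=1,\ y>0\}.$$
A curve in $\mathbf H$ generates the hypersurface $\{(\zeta,y\omega):\omega\in\mathbf S^{m-2}\}$ of $\mathbf S^m$, whose area is a multiple of $\int y^p\,\mathrm ds$. Rotations and complex conjugation act on $\mathbf H$ through $\zeta$. Call the curve *minimal* if the hypersurface is minimal. With $\zeta=|\zeta|e^{\mathbf ix}$, a minimal curve parametrised by arclength satisfies, for some constant $J$,
$$x'=\frac{J}{y^p(1-y^2)},\qquad y'^2=1-y^2-J^2y^{-2p}.\tag{4}$$

Let $b_*=(m-1)^{-1/2}$. The circle $|\zeta|=b_*$ is minimal and generates a Clifford hypersurface. Denote the cone over this hypersurface by $\mathscr C$. It is generated by a circular cone in the half space $\{y>0\}$. Closing that cone with a disc shows that $\mathscr C\cap\mathbf B(0,1)$ can be completed by a smooth compact cap outside the ball.

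For $|b|\le b_*$, let $g_b(s)$ be the minimal curve with $\zeta(0)=-\mathbf ib$ and $\zeta'(0)=1$. It has $J=b(1-b^2)^{p/2}$. For $0<b<b_*$, the function $y$ is periodic with some least period $\Lambda(b)$, during which $x$ increases by some $\Phi(b)$. Thus
$$g_b(s+\Lambda(b))=e^{\mathbf i\Phi(b)}g_b(s).$$
The function $y^{2p}(1-y^2)$ has a nondegenerate maximum on the circle, so $\Lambda$ and $\Phi$ are analytic on $(0,b_*]$. Writing $|\zeta|=\sin(\beta+u)$ with $\sin\beta=b_*$, the equation linearised at the circle is $u_{xx}=-2u$. Hence $\Phi(b_*)=\sqrt2\,\pi$.

**4.2 Lemma.** *Let $c(b,\xi)=g_b(\Lambda(b)\xi)$, let $y$ be its last coordinate, and let $\mathcal D=b\,\partial_b$.*

*Then $\Lambda(b)$ and $\Phi(b)$ tend to $\pi$ as $b\to0+$. For $0<b\le b_*$, $0\le\xi\le1$ and $k=1,2$ there holds*
$$|\mathcal D^k\Lambda|+|\mathcal D^k\Phi|+|\mathcal D^kc|+|\partial_\xi\mathcal Dc|=O(1),\qquad|\mathcal Dy|=O(y),\qquad|\partial_\xi^2c|=O(1/y),\qquad b=O(y).$$

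*Proof.* Only small $b$ need be considered. The part of $g_b$ up to its first transversal crossing of $y=1/2$ depends smoothly on $b$, including at $b=0$. By symmetry, it remains to treat the neck $y\le1/2$.

Let $\rho$ be the minimum of $y$. Then $\rho^p(1-\rho^2)^{1/2}=J$, so $b=O(\rho)$, and $\log\rho$ has bounded derivatives as a function of $\log b$. Parametrise the neck by $\sigma$, where $y^2=\rho^2+\sigma^2$. With $G(\eta)=\eta^p(1-\eta)$, put
$$M=y^{2-2p}\textstyle\int_0^1G'(\rho^2+\tau\sigma^2)\,\mathrm d\tau\asymp1 .$$
Then (4) becomes
$$\frac{\mathrm ds}{\mathrm d\sigma}=M^{-1/2},\qquad\frac{\mathrm dx}{\mathrm d\sigma}=\Big(\frac\rho y\Big)^p\frac{(1-\rho^2)^{1/2}}{1-y^2}M^{-1/2}.$$

Call a function *tame* if it is bounded together with all its iterated derivatives along $\rho\partial_\rho$ and $y\partial_\sigma$. The functions $y$, $\rho/y$ and $\sigma/y$ are tame, and $M$ is a polynomial in them. Hence both derivatives above are tame. If $s$ and $x$ are measured from $\sigma=0$, integration shows that $s/y$ and $x/y$ are tame.

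Evaluating at $y=1/2$ gives the bounds for $\Lambda$ and $\Phi$. Since $s=\Lambda(b)(\xi-1/2)$, the fields $\mathcal D$ and $y\partial_\xi$ are combinations of $\rho\partial_\rho$ and $y\partial_\sigma$ with tame coefficients. This gives the bounds for $c$ and $y$.

Finally, $\int(\rho/y)^p\,\mathrm d\sigma\to0$ and $M$ tends to $1-y^2$ for $\sigma\neq0$, while $g_0$ is half a great circle. The two limits follow. ∎

**4.3.** For small $|a|$, the minimal curve with $u(0)=0$ and $u_x(0)=a\sin\beta$ is a graph
$$u=\mathcal U(a,k(a)x).$$
Here $\mathcal U$ is analytic and has period $1$ in its second variable, $\mathcal U(0,\cdot)=0$, and $\mathcal U(a,0)=0$. The frequency $k$ is analytic and even, and it is the reciprocal of the corresponding value of $\Phi$. By 4.1 and 4.2, the analytic function $\Phi$ is not constant. Hence there are $c_0\ne0$ and a positive integer $\nu$ with
$$k(a)=k(0)+c_0a^{2\nu}(1+O(a^2)).\tag{5}$$

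## 5 Smooth examples

For $m\ge4$ the links are generated by long curves which slowly reverse their direction. For $m=3$ they are flat tori whose frequencies run through a cycle.

**5.1 Lemma.** *There are $\ell_0$ and a smooth family of closed immersed curves $\gamma_\ell$ in $\mathbf H$, for $\ell\ge\ell_0$, with the following three properties.*

1. *The rotation index of $\gamma_\ell$ in $\mathbf H$, identified with a disc, is $1$.*
2. *The generated link has area $\asymp\ell$, and $\gamma_\ell$ winds at least a fixed multiple of $\ell$ times along the circle $|\zeta|=b_*$.*
3. *If $|\ell'(t)|+|\ell''(t)|\le1/\ell(t)$, then the hypersurface in $\mathbf R^{m+1}$ with links generated by $\gamma_{\ell(t)}$ satisfies $|z||\mathbf h|=O(1/\ell)$.*

*Proof.* Fix a smooth nondecreasing $\chi$ on $[0,\infty)$ with $\chi(s)=s$ near $0$ and $\chi(s)=1$ for $s\ge1$. For integers $i\ge0$ put
$$b_i=b_*\chi\big((i+\tfrac12)/\ell\big),\qquad x_i=\textstyle\sum_{l<i}\Phi(b_l).$$
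Define $c_\ell(\xi)=e^{\mathbf ix_i}c(b_i,\xi-i)$ for $i\le\xi\le i+1$, and $c_\ell(-\xi)=e^{\mathbf i\pi}c_\ell(\xi)$.

On the two sides of $\xi=i\ge1$ this curve has the form $e^{\mathbf ix_i}g_b(\Lambda\cdot(\xi-i))$, with $(b,\Lambda)$ equal to $(b_{i-1},\Lambda(b_{i-1}))$ and $(b_i,\Lambda(b_i))$ respectively. On a fixed small interval about $i$, interpolate between these two pairs by a fixed step function. Near $\xi=0$, interpolate symmetrically between $-b_0$ and $b_0$ in the same way.

The function $\Lambda$ is uniformly continuous, so the modified curve is a smooth immersion for large $\ell$. The map $(b,s)\mapsto g_b(s)$ is smooth for $|b|\le b_*$ and small $|s|$, and consecutive values of $b$ differ by $O(1/\ell)$. Hence the link has mean curvature $O(1/\ell)$ on the interpolation intervals. Elsewhere it is minimal.

For $k=1,2$ one has $\partial_\ell^k\log b_i=O(\ell^{-k})$, and $b_i$ is locally independent of $\ell$ for $i>\ell$. By 4.2, $\partial_\ell^kx_i=O(\ell^{1-k})$, and therefore
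$$|\partial_\ell c_\ell|+|\partial_\ell^2c_\ell|+|\partial_\xi\partial_\ell c_\ell|+|\partial_\ell y|/y=O(1),\qquad|A|=O(1/y)=O(\ell).\tag{6}$$

For $|\xi|\ge\ell+2$, the curve runs along the circle, counterclockwise as $|\xi|$ increases. Restrict it to $|\xi|\le2\ell$ and rotate it so that its ends lie at $\zeta=\pm b_*$. The angle of this rotation has bounded first and second derivatives in $\ell$, so (6) persists. The complex conjugate curve has the same ends and approaches them clockwise. The two curves therefore form a smooth closed curve.

Inserting a full turn in a counterclockwise or clockwise circular part changes the rotation index by $\pm1$. A number of insertions independent of $\ell$ makes the index $1$. The second property is now clear, and the third follows from (6) and 3.1. ∎

**5.2 Lemma.** *Suppose $m=3$ and $N$ is a large integer. Then there is a minimal immersion $f_N$ of the torus into $\mathbf S^{15}$, of area $\asymp N$, each of whose values is attained at least $N$ times. The cones over $f_N$ and $f_{N+1}$ are joined, up to exchanging the factors of $\mathbf C^4\times\mathbf C^4$, by a smoothly immersed move of size $(N,N^{-3/2})$ and duration $O(N^2)$, whose links have area $\asymp N$.*

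*Proof.* For integers $i,j$ and $(x,y)\in(\mathbf R/2\pi\mathbf Z)^2$ let
$$e_{ij}=2^{-1/2}\big(e^{\mathbf i(ix+jy)},e^{\mathbf i(ix-jy)}\big)\in\mathbf C^2.$$
Suppose $\mu_l\ge0$ and $\sum\mu_l=1$. The map $f$ with components $\mu_l^{1/2}e_{i_lj_l}$ induces the metric $P\,\mathrm dx^2+Q\,\mathrm dy^2$, where
$$(P,Q)=\textstyle\sum_l\mu_l(i_l^2,j_l^2).$$
Its mean curvature in the sphere, $\Delta f+2f$, has components
$$(2-i_l^2/P-j_l^2/Q)\,\mu_l^{1/2}e_{i_lj_l}.\tag{7}$$

Consider triples of integers $(i,j,s)$ with $i\in\{0,1\}$, $j\asymp N$ and $0\le s=O(N^{1/2})$. The line through $(i^2,j^2)$ and $(4,s^2)$ has intercepts
$$2P=\frac{4j^2-i^2s^2}{j^2-s^2},\qquad2Q=\frac{4j^2-i^2s^2}{4-i^2}.\tag{8}$$
Since $P=2+O(1/N)$, the point $(P,Q)$ lies between the two given points. Hence unique weights make $(\mu^{1/2}e_{ij},(1-\mu)^{1/2}e_{2s})$ a minimal immersion into $\mathbf S^7\subset\mathbf C^4$ with metric given by (8). Let $f_N$ correspond to $(0,N,0)$. It has period $2\pi/N$ in $y$.

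Call two triples *adjacent* if their values of $P$ and of $Q$ agree up to factors $1+O(N^{-3/2})$. For the immersions $f,\tilde f$ of adjacent triples, consider $(\cos\tau\,f,\sin\tau\,\tilde f)$ with $0\le\tau\le\pi/2$. By (7), its mean curvature is $O(N^{-3/2})$, and its second fundamental form is bounded. Varying $\tau$ in time $N^{3/2}$ gives, by 3.1, a move of size $(N,N^{-3/2})$. Successive moves use the two factors $\mathbf C^4$ alternately.

By (8), $(i,j,s)$ is adjacent to $(i,j,s+1)$. Also $(0,j,s)$ is adjacent to $(1,r,s)$ whenever $4r^2=3j^2+s^2+O(N^{1/2})$. Let $r$ be the least positive integer with $4r^2\ge3(N+1)^2$. Let $s_0$ and $s_1$ be integers nearest to $(4r^2-3N^2)^{1/2}$ and $(4r^2-3(N+1)^2)^{1/2}$. Both are $O(N^{1/2})$. The path
$$(0,N,0)\to(0,N,s_0)\to(1,r,s_0)\to(1,r,s_1)\to(0,N+1,s_1)\to(0,N+1,0)$$
therefore consists of $O(N^{1/2})$ steps between adjacent triples. ∎

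**5.3 Theorem.** *Suppose $m\ge4$ and $n=m+1$, or $m=3$ and $n=16$. Then the following two statements hold.*

1. *There are a closed $m$ dimensional manifold and a finite number $\Gamma$ such that, for every $N$, some smooth immersion of that manifold into $\mathbf R^n$ has energy at most $\Gamma$ and a point of multiplicity at least $N$.*
2. *There is a compactly supported $V$ satisfying the general hypothesis in $\mathbf R^n$ which is induced by a smooth proper immersion into $\mathbf R^n\setminus\{0\}$ and has $\boldsymbol\Theta^m(\|V\|,0)=\infty$.*

*Proof.* Suppose $m\ge4$. Apply 5.1 with $\ell(t)^2$ a smoothed version of $\ell_0^2+\min\{t,T-t\}$ on $[0,T]$, chosen so that $\ell=\ell_0$ near both ends. The energy is at most a multiple of
$$\int_0^\infty(\ell_0^2+t)^{(1-m)/2}\,\mathrm dt<\infty,$$
whereas the multiplicity at $t=T/2$ tends to infinity with $T$.

By the Whitney–Graustein theorem [Whi37], $\gamma_{\ell_0}$ is regularly homotopic in $\mathbf H$ to a round circle. Performing this homotopy as $t$ varies and then adding a disc closes either end of the generating surface within $\{y>0\}$. Up to scaling, these caps do not depend on $T$. The result is an immersion of $\mathbf S^2\times\mathbf S^{m-2}$.

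Suppose $m=3$. The move from $f_N$ to $f_{N+1}$ in 5.2 has energy $O(N^2\cdot N\cdot N^{-9/2})=O(N^{-3/2})$, which is summable. Run these moves from a fixed $N_0$ up to $N$, and then traverse the same family of links backwards. Close both ends with fixed immersed solid tori, which exist by general position [Whi36]. This proves the first statement.

For the second, omit the return and the inner cap. The area of the link then tends to infinity, at most polynomially in $t$, and 3.3 applies. ∎

**5.4 Remark.** If also $n\ge2m+1$, a small perturbation yields closed *embedded* submanifolds of $\mathbf R^n$ with bounded energy and unbounded density ratios. The flat minimal tori used in 5.2 are classical, see [Bry85].

## 6 Hypersurfaces with prescribed growth

This section joins $\theta\mathscr C$ to $2\theta\mathscr C$ at the least cost permitted by 2.2. All varifolds lie in $\mathbf R^{m+1}$ and are described in the coordinates $(t,x,u)$ of Section 4, with $x$ taken modulo $2\pi$.

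**6.1.** A *wave* with amplitude $a(t,x)$ and phase $\varphi(t,x)$ is the pair of graphs
$$u=\mathcal U(\pm a,\varphi),\qquad\text{where }\varphi_x=k(a)\text{ wherever }a\ne0 .$$
Differentiation shows that the mean curvature of its links is $O(|a_x|+|a_{xx}|)$. Moreover $\mathcal U(a,\cdot)=O(|a|)$, together with all derivatives in the phase. Thus 3.1 gives
$$|z||\mathbf h|=O\big(|\mathrm Da|+|\mathrm D^2a|+|a|(|\varphi_t|+|\varphi_{tt}|)\big),\tag{9}$$
provided $\mathrm Da$, $\mathrm D^2a$, $\varphi_t$ and $\varphi_{tt}$ are bounded.

An *insert* is a wave over $[-L,L]$ whose amplitude has the same constant value near both ends, with $\varphi(\pm L)\in\mathbf Z$ if that value is nonzero. If $L\in2\pi\mathbf Z$, both graphs close up smoothly. If in addition $a=0$, the insert equals $(2L/\pi)\mathscr C$.

**6.2.** For large integers $w$ define $a_w>0$ by
$$2w(1+a_w^2)^{-1/2}=2w-1.$$
Then $a_w\asymp w^{-1/2}$. A *stroke of order $w$ and length $s\in\mathbf Z$* is the following move. It involves a multiple of $\mathscr C$, called the *reservoir*, and $w$ inserts with end amplitude $a_w$ and half lengths $L_i\in2\pi\mathbf Z$.

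- Vary $\xi$ from $0$ to $2\pi s$, and let the inserts have half lengths $L_i+\xi(t)$.
- Multiply all their heights $u$ by $(1+\xi'(t)^2\sin^2\beta)^{-1/2}$.
- Remove from the reservoir $2w-1$ copies of the part of $\mathscr C$ over $[-\xi,\xi]$, counted with multiplicity. If $\xi<0$, add the corresponding copies instead.

The reservoir must be large enough to stay nonnegative.

*A stroke has no singular first variation.* Indeed, all boundaries lie on the two junctions $x=\pm\xi(t)$, $u=0$. There the metric is conformal to $\mathrm dt^2+\sin^2\beta\,\mathrm dx^2+\mathrm du^2$. Each graph vanishes along the junction, so $u_t=\mp\xi'u_x$. The factor above therefore makes its slope normal to the junction exactly $\pm a_w$. The outward conormals of the $2w$ graphs add up to $2w-1$ times the corresponding conormal in $\mathscr C$. This cancels the contribution of the reservoir.

In the strokes below, the first three derivatives of $\xi$ are bounded by a common small number $\eta$. The factor then changes (9) by only $O(a_w\eta^2)$. After the stroke, the inserts are closed again and the reservoir has lost $2s(2w-1)$ copies of $\mathscr C$.

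**6.3 Lemma.** *If $\theta$ is a large power of $2$, there is a move from $\theta\mathscr C$ to $2\theta\mathscr C$ of duration $O(\theta^2)$ and energy $O(\theta^{3-m})$, whose links have area $\asymp\theta$.*

*Proof.* Fix a power $w$ of $2$ which is large enough for 6.2, and let $\ell=\theta/(8w)$. Fix a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ near $0$ and to $0$ on $[1,\infty)$. Consider $w$ inserts with amplitude
$$a=\lambda a_w\chi\big((L-|x|)/\ell\big).$$
On each half of $[-L,L]$, normalise the phase to vanish at the end. No matching is needed in the middle, where $a=0$.

For $\lambda=0$ and $L=2\pi\ell$, the inserts make up $4w\ell=\theta/2$ copies of $\mathscr C$. Take them from the given cone and regard the rest as the reservoir. Perform three steps, each in time $\ell^2$: vary $\lambda$ from $0$ to $1$, make a stroke of order $w$ and length $\ell$, and return $\lambda$ to $0$.

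In each step, the first and second derivatives of $a$ are $O(1/\ell)$, and so are $\varphi_t$ and $\varphi_{tt}$. By (9), the size is $(\theta,1/\ell)$. The reservoir loses $2\ell(2w-1)<\theta/2$ copies, and the inserts gain $4w\ell$. The net gain is $2\ell$. Repeat the procedure $4w$ times. ∎

For $m=3$ these energies are not summable. In the next lemma the inserts keep an almost constant amplitude, and strokes of two consecutive orders are played against each other.

**6.4 Lemma.** *Suppose $m=3$, $w$ is a large power of $2$, and $\theta=8w^{\nu+2}$, with $\nu$ as in (5).*

*Then there is a move from $\theta\mathscr C$ to $2\theta\mathscr C$ of duration $O(w\theta^2)$ and energy $O(w^{-1/2})$, whose links have area $\asymp\theta$.*

*Proof.* Put $\alpha=a_w$, $P=w^{\nu+1}$ and $L_0=2\pi P$. Let $Q$ be an integer nearest to $k(\alpha)L_0$. Then $P\alpha^{2\nu}\asymp w$ and $\theta=8wP$. By (5), the functions
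$$K(b)=\frac{k(\alpha b)-k(0)}{c_0\alpha^{2\nu}}$$
converge smoothly on bounded sets to $b^{2\nu}$ as $w\to\infty$. Since $a_w^2-a_{w+1}^2=O(w^{-2})$, also
$$k(a_{w+1})-k(a_w)=O(1/P).$$
There will be $w+1$ inserts. They take $4P(w+1)$ copies of $\mathscr C$, leaving a reservoir of at least $\theta/3$.

*Step 1: creation of the inserts.* Fix a nonzero, smooth, even $\chi\ge0$ with compact support in $(-1,1)$. On $[-L_0,L_0]$ consider
$$a=\alpha\big(\mu+\lambda\chi(x/L_0)\big),\qquad\varphi=\textstyle\int_0^xk(a),\qquad\mu,\lambda\ge0.$$
This is an insert if $\mu=0$ or $\varphi(L_0)=Q$. The second condition reads
$$\textstyle\int_0^1K(\mu+\lambda\chi)=K(1)+O(1/w),$$
where the right side is independent of $(\mu,\lambda)$. The left side converges smoothly to a homogeneous polynomial which is positive on the closed quadrant away from the origin. The solutions therefore contain an arc from $\mu=0$ to $\lambda=0$, with derivatives bounded independently of $w$.

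Move from $(0,0)$ along $\mu=0$ to this arc, and then along the arc, each in time $wP$. The derivatives of $a$ are $O(\alpha/P)$, while $\varphi_t$ and $\varphi_{tt}$ are $O(P\alpha^{2\nu}/(wP))=O(1/P)$. By (9), the energy is
$$O\big(wP\cdot\theta\cdot(\alpha/P)^3\big)=O(w^{-3/2}).$$
At the end, the amplitude is constant and $\varphi=Qx/L_0$.

*Step 2: a family of inserts.* Fix a smooth odd function $\sigma$ equal to $\pm1$ near $\pm1$. For $|L-L_0|\le2\pi$ and $\kappa=k(\alpha)+O(1/P)$ define
$$\varphi=\kappa x+(Q-\kappa L)\sigma(x/L),\qquad a=k^{-1}(\varphi_x),$$
using the branch of $k^{-1}$ through $\alpha$. Here $Q-\kappa L=O(1)$, so $\varphi_x=k(\alpha)+O(1/P)$. The convergence of $K$ shows that $a$ is defined and that $a=\alpha(1+O(1/w))$. This is an insert with end amplitude $k^{-1}(\kappa)$. Step 1 ended with $\kappa=Q/L_0$ and $L=L_0$.

Suppose that, in time $wP$, either $\kappa$ is varied by $O(1/P)$ or $L$ is varied by $2\pi$. Then $\varphi_t$ and $\varphi_{tt}$ are $O(1/(wP))$, and the first and second derivatives of $\varphi_x$ are $O(P^{-2})$. Inverting $K$ gives
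$$|\mathrm Da|+|\mathrm D^2a|=O(\alpha^{1-2\nu}P^{-2})=O(\alpha^3/P).$$
Since $\alpha^3/P\asymp\alpha/(wP)\asymp\alpha/\theta$, estimate (9) yields
$$|z||\mathbf h|=O(\alpha/\theta).\tag{10}$$
The same bound holds for inserts at rest.

*Step 3: the cycle.* Use the following two operations.

- $\mathrm F_i$: set $\kappa=k(a_w)$, and make a stroke of order $w$ and length $1$ with all inserts except the $i$-th.
- $\mathrm B$: set $\kappa=k(a_{w+1})$, and make a stroke of order $w+1$ and length $-1$ with all inserts.

Perform $\mathrm F_1,\mathrm B,\mathrm F_2,\mathrm B,\dots,\mathrm B,\mathrm F_{w+1}$. Every insert is lengthened $w$ times and shortened $w$ times, and always satisfies $|L-L_0|\le2\pi$. The reservoir never falls by more than $4w$, and its total change is
$$-(w+1)\cdot2(2w-1)+w\cdot2(2w+1)=2 .$$

Repeat this cycle $\theta/2$ times. This takes time $O(\theta\cdot w\cdot wP)=O(w\theta^2)$. By (10), the energy is
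$$O\big(w\theta^2\cdot\theta\cdot(\alpha/\theta)^3\big)=O(w^{-1/2}).$$
Finally, return $\kappa$ to $Q/L_0$ and reverse Step 1. ∎

**6.5 Theorem.** *Suppose $r_j$ decreases strictly to $0$ and*
$$\textstyle\sum_j2^j\big(1+\log(r_j/r_{j+1})\big)^{1-m/2}<\infty.$$

*Then there is a compactly supported $V$ satisfying the general hypothesis in $\mathbf R^{m+1}$ such that $2^{-j}D(0,r_j)$ tends to the mass of $\mathscr C$ in the unit ball. Moreover, $D(0,r)\asymp2^j$ for $r_{j+1}\le r\le r_j$ and large $j$.*

*Proof.* Let $\gamma=2$ if $m\ge4$, and $\gamma=2+1/(\nu+2)$ if $m=3$. In both cases $\gamma(m/2-1)>1$. By 6.3 and 6.4 there is a geometric sequence of powers $\theta'$ of $2$, each admitting a move from $\theta'\mathscr C$ to $2\theta'\mathscr C$ of duration $O(\theta'^\gamma)$ and energy $O(\theta'^{\,1+\gamma(1-m/2)})$.

Suppose $\theta$ is a power of $2$, $T$ is large, and $T\le\theta^\gamma$. Choose $\theta'\le\theta$ in this sequence such that $\theta'^\gamma\asymp T$ and the duration is at most $T$. Taking the move with multiplicity $\theta/\theta'$ joins $\theta\mathscr C$ to $2\theta\mathscr C$ within time $T$, with energy $O(\theta T^{1-m/2})$.

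The hypothesis forces $T_j=\log(r_j/r_{j+1})\to\infty$. For large $j$, let $V$ equal $2^j\mathscr C$ on the first half of the interval $-\log r_j\le t\le-\log r_{j+1}$. On the second half use the move just described, with $\theta=2^j$ and $T=\min\{T_j/2,2^{j\gamma}\}$. The total energy is at most a multiple of
$$\sum_j2^jT_j^{1-m/2}+\sum_j2^{j(1+\gamma(1-m/2))}<\infty .$$
Add the outer cap of 4.1 and apply 3.3. The links on the $j$-th interval have area $\asymp2^j$, and $T_j\to\infty$. Integration in $t$ gives both assertions on $D$. ∎

Since $\mathbf R^{m+1}\subset\mathbf R^n$, this and 2.2 prove the characterisation stated in the introduction.

**6.6 Corollary.** *Suppose $0<\lambda<m/2-1$. Then there is a compactly supported $V$ satisfying the general hypothesis in $\mathbf R^{m+1}$ such that $D(0,r)/\log(1/r)^\lambda$ stays between two positive constants as $r\to0+$. In particular, $\boldsymbol\Theta^m(\|V\|,0)=\infty$.*

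*Proof.* Apply 6.5 with $\log(1/r_j)=2^{j/\lambda}$. ∎

**6.7 Remark.** The ansatz in 6.1 is that of Whitham's theory of slowly modulated waves [Whm65].

## 7 Sharpness of the Lorentz condition

For $\mathbf h\in L^{m,q}$ with $q$ close to $2$, the mean curvature of the links must be smaller than every negative power of their area. This is achieved with networks on $\mathbf S^2\subset\mathbf C\times\mathbf R$, in which the force needed to lay down one more equator passes through a long train of gears.

**7.1.** If $m=3$, let $n=4$ and let $\pi:\mathbf S^3\to\mathbf S^2$ be the Hopf map, see [Pin85]. If $m\ge4$, let $n=m+2$ and let $\pi$ be the projection of
$$b_*\mathbf S^2\times(1-b_*^2)^{1/2}\mathbf S^{m-2}\subset\mathbf S^{n-1}$$
onto $\mathbf S^2$. In both cases, $\pi$ is a Riemannian submersion after the metric of $\mathbf S^2$ is multiplied by a constant $\kappa^2$. The mean curvature in $\mathbf S^{n-1}$ of the preimage of a curve has length proportional to the geodesic curvature of that curve. The cone over the preimage of a great circle is congruent to $\mathscr C$.

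A *network* is a finite family of curves with positive integer weights whose ends are grouped into junctions. It is *balanced* if the weighted unit tangents at each junction sum to zero.

**7.2 Lemma.** *Suppose a smooth family of balanced networks, of total weighted length $O(N)$, is constant in $t$ near the ends of a time interval. Suppose each curve has speed bounded below, bounded derivatives up to order four, and geodesic curvature $O(\varepsilon)$. Suppose those derivatives which involve $t$ are $O(\varepsilon)$. Arcs of the equator of arbitrary length are also permitted, provided their ends move along the equator.*

*Then, for small $\varepsilon$, the cones over the preimages of the first and last networks are joined by a move of size $(N,\varepsilon)$.*

*Proof.* Suppose a junction moves with velocity $v$. Let $L=(1+\kappa^2v\otimes v)^{1/2}$. Near the junction, apply $L$ to all curves ending there, using normal coordinates and a fixed cutoff. This changes the curves by $O(\varepsilon^2)$ in $C^2$, as functions of both variables. Equatorial arcs are left unchanged, since $L$ preserves their direction.

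In the product metric $\mathrm dt^2+\kappa^2g_{\mathbf S^2}$, the component of $(0,Le)$ orthogonal to $(1,v)$ has squared length
$$\kappa^2|Le|^2-\frac{\kappa^4(Le\bullet v)^2}{1+\kappa^2|v|^2}=\kappa^2|e|^2 .$$
The conormals of the swept surfaces are therefore the images of the original unit tangents under one linear map. Hence their weighted sum vanishes. This persists under horizontal lifting and under the conformal change to the Euclidean metric. Finally, apply 3.1 in local trivialisations of $\pi$. ∎

**7.3 Definition.** A *gear* consists of smooth maps $Z_0,\dots,Z_{2L+1}:\mathbf R/2\pi\mathbf Z\to\mathbf S^1\subset\mathbf C$ and nonnegative integers $w_{li}$, for $1\le l\le L$ and $0\le i\le2l+1$. It is required that $Z_0=1$, $Z_1(x)=e^{\mathbf ix}$, and, for each $l$,
$$\textstyle\sum_iw_{li}Z_i=0,$$
with $w_{l,2l}Z_{2l}$ and $w_{l,2l+1}Z_{2l+1}$ everywhere linearly independent over $\mathbf R$. Its *output* is a smooth real function $f$ with $Z_{2L+1}=e^{\mathbf if}$.

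**7.4 Lemma.** *For every $\eta>0$ there is a gear whose output satisfies $|f'-2|<\eta$.*

*Proof.* Finitely many gears can be combined into one by concatenating their lists. Let $\mathcal A$ be the $C^1$ closure of the combinations, with nonnegative rational coefficients, of maps occurring in gears.

Suppose $Y=\sum w_iZ_i$ has nonnegative integer coefficients and vanishes nowhere. For large $w$, one may append the pair
$$-\frac Y{|Y|}e^{\pm\mathbf i\delta},\qquad\cos\delta=\frac{|Y|}{2w},$$
in either order, both with weight $w$. As $w\to\infty$, the pair converges in $C^1$ to $\mp\mathbf iY/|Y|$. By approximation, $\pm\mathbf iY/|Y|$ is a $C^1$ limit of last maps of gears for every nowhere vanishing $Y\in\mathcal A$.

It follows that $\mathcal A$ is a closed complex vector space which is stable under $Y\mapsto Y/|Y|$. Thus it contains
$$(1+ce^{\mathbf ix})^{1/2}(1+\bar ce^{-\mathbf ix})^{-1/2}\qquad\text{for }|c|<1.$$
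Differentiating twice with respect to $c$ at $0$ shows $e^{2\mathbf ix}\in\mathcal A$. Hence $\mathbf ie^{2\mathbf ix}$ is a $C^1$ limit of last maps of gears. ∎

**7.5 Theorem.** *Suppose $m=3$ and $n=4$, or $m\ge4$ and $n=m+2$.*

*Then there is a compactly supported $V$ satisfying the general hypothesis in $\mathbf R^n$ such that $\mathbf h\in L^{m,q}$ for every $q>2$ and $\boldsymbol\Theta^m(\|V\|,0)=\infty$.*

*Proof.* Fix a small $\eta>0$ and a gear as in 7.4. In Steps 1 to 3, constants may depend on this gear.

*Step 1: a gear under load.* Place *nodes* at the points $(e^{\mathbf ix_i},0)$ of the equator, with $x_0=0$. For small $p_l\in\mathbf C$, join both points $(p_l,\pm(1-|p_l|^2)^{1/2})$ to the $i$-th node by shortest arcs of weight $w_{li}$. The length of this network is
$$F=2\sum_{l,i}w_{li}\arccos(p_l\bullet e^{\mathbf ix_i})=\text{const}-2\sum_lp_l\bullet\sum_iw_{li}e^{\mathbf ix_i}+O(|p|^3).\tag{11}$$
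The sum of the weighted unit tangents at a junction is minus the gradient of the length with respect to that junction. At a node it is tangent to the equator, by reflection symmetry.

Given $x_1=x$ and a small number $\tilde\tau$, consider the system
$$\partial_{p_l}F=0\ \ (1\le l\le L),\qquad\partial_{x_i}F=0\ \ (2\le i\le2L),\qquad\partial_{x_{2L+1}}F=\tilde\tau$$
for the $p_l$ and $x_2,\dots,x_{2L+1}$. For $\tilde\tau=0$, it is solved by $p=0$ and $e^{\mathbf ix_i}=Z_i(x)$. At this solution the second derivatives of $F$ in $p$ alone, and in the angles alone, vanish. The mixed ones form a block triangular matrix, which is invertible by 7.3. The implicit function theorem gives a smooth solution for small $\tilde\tau$, periodic in $x$ modulo $2\pi$.

Let $\tau=-\partial_{x_1}F$ and $\tilde x=x_{2L+1}$. Differentiating the identities $\sum_iw_{li}Z_i=0$ and using (11) gives $\tau=f'(x)\tilde\tau+O(\tilde\tau^2)$. Hence, for small $|\tau|$, there is a smooth map of the cylinder
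$$\Psi(x,\tau)=(\tilde x,\tilde\tau)=\big(f(x)+O(\tau),\ \tau/f'(x)+O(\tau^2)\big).$$
At $\tau=0$ its differential is upper triangular, with diagonal entries $f'$ and $1/f'$. Choose a norm giving sufficient weight to $\tau$, and then a large integer $K$. On $|\tau|\le1/K$ one has $\|\mathrm D\Psi\|\le2+\eta$ and $|\tilde\tau|\le|\tau|/(2-\eta)$. By the chain rule, the iterates $\Psi^i=(\cdot,\tau_i)$ satisfy
$$|\tau_i|\le(2-\eta)^{-i}/K,\qquad\|\mathrm D^k\Psi^i\|=O\big((2+\eta)^{ki}\big)\quad\text{for }k\le4.\tag{12}$$

*Step 2: the train.* Superpose the $j$ networks corresponding to $(x,\tau),\Psi(x,\tau),\dots,\Psi^{j-1}(x,\tau)$, with all weights multiplied by $K$. Identify their nodes at $x_0=0$ to form the *fixed node*. Identify the last node of each with the node $x_1$ of the next.

The derivative of the total length vanishes at all junctions except three. It equals $-K\tau$ at the first node $x$ and $K\tau_j$ at the last node. By rotation invariance it equals $K\tau-K\tau_j$ at the fixed node.

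To cancel the terms $\pm K\tau_j$, add two closed curves, one through the last node and one through the fixed node. Each is a great circle through the poles, bent symmetrically about the equator so as to have a corner at its node. By (12), these curves can be chosen to depend smoothly on the node and on $\tau_j$, with curvature $O((2-\eta)^{-j})$.

Now let $(x,\tau)$ follow the three segments
$$(0,0)\to(0,1/K)\to(2\pi,1/K)\to(2\pi,0).$$
On the first and third segments, the first node coincides with the fixed node, so the terms $\mp K\tau$ cancel. On the second, $K\tau=1$, and they are cancelled by adding the equatorial arc from $0$ to $x$ with weight $1$. At the end of that segment the arc has become a whole equator, which is retained.

The network is therefore balanced throughout. It returns to its initial position with one additional equator.

Traverse each segment in time $4^j$. Since $(2+\eta)/4<1/(2-\eta)$, the estimates (12) verify the hypotheses of 7.2 with $\varepsilon=(2-\eta)^{-j}$.

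*Step 3: from $N$ to $N+1$ equators.* At $\tau=0$ the train consists of meridians running from pole to pole. Add the opposite meridians and keep them at rest. They are balanced by themselves, and the union consists of $O(j)$ great circles.

Given $N$ copies of the equator, choose $j\asymp N$ so that at most half of them are needed. Rotate these into position, carry out Step 2, and rotate them back, taking time $4^j$ for each rotation. For large $N$, this yields a move from $N$ to $N+1$ equators of size $(N,(2-\eta)^{-j})$ and duration $O(4^j)$. The areas of its links are comparable to $N$, with constants independent of the gear.

For $2<q\le m$, the contribution of this move to the sum in 3.3 is
$$O\big(N^{q/m}4^j(2-\eta)^{-qj}\big).\tag{13}$$
If $(2-\eta)^q>4$, this is summable in $N$.

*Step 4: conclusion.* Choose $q_l\le m$ decreasing to $2$, and gears with $(2-\eta_l)^{q_l}>4$. Choose $N_1<N_2<\cdots$ so that, for the $l$-th gear and the exponent $q_l$, the contributions (13) with $N\ge N_l$ sum to at most $2^{-l}$. Use the $l$-th gear for $N_l\le N<N_{l+1}$. Concatenate all these moves and add the outer cap of 4.1.

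Every term of the resulting sums is at most $1$, so it decreases when the exponent increases. The sum in 3.3 therefore converges for every $q$ with $2<q\le m$. Hence $V$ satisfies the general hypothesis, and $\mathbf h\in L^{m,q}$ for all $q>2$. The areas of the links tend to infinity, so $\boldsymbol\Theta^m(\|V\|,0)=\infty$. ∎

**7.6 Remark.** A gear is a planar linkage. Lemma 7.4 is a simple approximate instance of the universality of linkages, due to Kempe [Kem76] and to Kapovich and Millson [KM02].
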